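\documentclass{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[british]{babel}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Om}{\Omega_\omega}
\newcommand{\Hu}{\mathcal H}
\newcommand{\Ne}{\mathcal N}
\newcommand{\cat}{{}^\frown}

\title{The Maximal Order Type of the Graph Minor Relation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Friedman, Robertson and Seymour have bounded the ordinal of the graph minor theorem from below by $\psi_0(\Om)$. Krombholz and Rathjen have given the upper bound $\psi_0(\Om^{\omega^\omega})$. We determine the exact value: the minor relation on finite graphs has maximal order type $\psi_0(\Om^2)$. Both inequalities rest on Bachmann-Howard collapses. For the upper bound, these convert the excluded minor structure theorem into an explicit assignment of ordinals to bad sequences. For the lower bound, they are simulated by graphs.
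\end{abstract}

\maketitle

\section{Introduction}

We start with the invariant that is to be computed. A \emph{space} is a set with a binary relation $\leq$, which need not be transitive. A finite sequence $x_0,\dots,x_{n-1}$ in a space is \emph{bad} if there are no $i<j$ with $x_i\leq x_j$.

\begin{definition}
A \emph{ranking} of a space $X$ assigns an ordinal to each bad sequence, so that proper extensions receive smaller values. The \emph{maximal order type} $o(X)$ is the least value that a ranking can give to the empty sequence.
\end{definition}

A quasi order has a ranking precisely if it is a well quasi order. In this case $o(X)$ is the largest order type of a linearization~\cite{dJP}. The graph minor theorem of Robertson and Seymour~\cite{GM20} says that the class $\mathcal G$ of finite graphs is well quasi ordered by the minor relation.

To describe $o(\mathcal G)$ we use the functions of Buchholz~\cite{Bu}. Put $\Omega_0=1$ and $\Omega_u=\aleph_u$ for $0<u\leq\omega$. Let $C_u(\alpha)$ be the closure of $\Omega_u$ under addition and under the maps $\xi\mapsto\psi_v\xi$ for $v\leq\omega$, applied to arguments $\xi<\alpha$ with $\xi\in C_v(\xi)$. Then $\psi_u\alpha$ is the least ordinal outside $C_u(\alpha)$.

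Friedman, Robertson and Seymour~\cite{FRS} showed that the graphs of bounded tree-width already reach $\psi_0(\Om)$. It follows that $\Pi^1_1\text{-}\mathbf{CA_0}$ cannot prove the graph minor theorem. Some thirty years later, Krombholz and Rathjen~\cite{KR} analysed the inductions in the proof of that theorem. They placed its ordinal strictly above $\psi_0(\Om)$ and at most at $\psi_0(\Om^{\omega^\omega})$, and they raised the problem of narrowing this range. We improve both bounds until they meet:

\begin{theorem}\label{thm:main}
We have $o(\mathcal G)=\psi_0(\Om^2)$.
\end{theorem}

The idea of the proof comes from Freund's work~\cite{Fr} on the Bachmann-Howard principle. For a functor $T$ on linear orders with finite supports, he calls $\vartheta:T_X\to X$ a Bachmann-Howard collapse if two conditions hold. First, the support of $\sigma$ lies below $\vartheta(\sigma)$. Secondly, $\sigma<\tau$ entails $\vartheta(\sigma)<\vartheta(\tau)$ whenever the support of $\sigma$ lies below $\vartheta(\tau)$. He presents the least such $X$ as a system of terms, which is mapped into any other by a recursion that uses only these two conditions. He also bootstraps strong orders from weak ones by repeated collapsing.

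For our upper bound we collapse the ranks of finite bad sequences. The support of a bad sequence of trees will consist of those sequences that a minimal bad sequence argument would derive from it (Theorem~\ref{thm:fix}). For the lower bound we show that graphs can simulate one collapse, at the price of a larger excluded clique (Lemma~\ref{lem:boot}).

Let us explain where the value comes from. Tree-decompositions of bounded but arbitrary adhesion cost one summand $\Om$. On a surface, this cost arises once for each label that can be spread over the whole surface. The genus, the boundary and the labels on the boundary turn out to cost less. So labels from an order of type $\alpha$ lead to about $\Om\cdot\alpha$. In a graph without a given clique minor, the labels are themselves graphs that are attached along boundedly many vertices. This lets $\alpha$ range up to some $\Omega_n$.

The graph minor theorem is not used in our proof. From graph minor theory we import four results, which are stated where they are needed: the duality theorem for tangles, the existence of linked branch-decompositions, a theorem on disjoint paths in surfaces, and the excluded minor structure theorem. The plan of Sections~\ref{sect:trees} to~\ref{sect:graphs} is due to Robertson and Seymour. This applies to the isolation of tangles~\cite{GM19}, the induction over labelled surfaces~\cite{GM20} and the linking of vortices~\cite{GM17} (see also~\cite{DKMW}). We reorganize their argument so that its ordinal cost becomes visible and optimal. Rankings for trees go back to~\cite{RW}, their connection with collapses to~\cite{FRW}, and the reduction of gap conditions to iterated fixed points to~\cite{FrGap}. The suggestion to reach $\Om\cdot\alpha$ by means of labels is made in~\cite{KR}. We argue in ordinary set theory throughout.

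\section{From Collapses to Rankings}\label{sect:collapse}

In this section we single out constructions on spaces whose rankings can be written down in terms of $\psi$. We show that they are closed under the formation of trees.

Let $\Hu_\gamma(K)$ be the closure of $K\cup\{0\}$ under addition, the natural sum $\oplus$ and the maps $\xi\mapsto\psi_u\xi$ on arguments $\xi<\gamma$ with $\xi\in C_u(\xi)$. The following facts from \cite[Section~1]{Bu} will be used freely:
\begin{itemize}
\item The ordinal $\psi_u\alpha$ is additively principal and lies in $[\Omega_u,\Omega_{u+1})$. For $u>0$ and $\xi\leq\Omega_u$ we have $\psi_u\xi=\omega^{\Omega_u+\xi}$.
\item From $\alpha<\beta$ and $\alpha\in C_u(\alpha)$ we get $\psi_u\alpha<\psi_u\beta$.
\item For $K\subseteq\Omega_u$ we have $\Hu_\gamma(K)\subseteq C_u(\gamma)$.
\end{itemize}

A \emph{ranked space} comes with a ranking $r$ that has values below $\Om$. The sum $X+Y$ has no comparisons between the summands and is ranked by natural sums. Finite spaces carry the relation of equality. Fix a ranked space $Q$ and finitely many of its elements, the \emph{parameters}.

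A \emph{construction} $W$ consists of a set of shapes, each with finitely many slots, and of a set of maps between the slots of any two shapes. Each shape may involve finitely many elements of $Q$. For a space $X$, the elements of $W(X)$ are the shapes with slots labelled in $X$. We put $w\leq w'$ if one of the given maps sends each slot of $w$, with label $x$ say, to a slot of $w'$ with a label $x'\geq x$.

For a finite sequence $\vec w$ in $W(X)$, let $K(\vec w)$ collect the ranks of two kinds of bad sequences: those formed from labels in $\vec w$, and those formed from parameters and elements of $Q$ involved in $\vec w$. Empty sequences are included.

\begin{definition}
Let $\Lambda>\Om$ be a multiple of $\Om$. We say that $W$ is \emph{bounded below $\Lambda$} if each ranked space $X$ admits a $\gamma\in[\Om,\Lambda)$ with $\gamma\in\Hu_\gamma(K(\langle\rangle))$ and a ranking $R$ of $W(X)$ with values $R(\vec w)\in\Hu_\gamma(K(\vec w))\cap\Om$.
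\end{definition}

This clearly holds for the identity, for $Q$ and for finite spaces.

\begin{lemma}\label{lem:closure}
Sums, products and compositions preserve boundedness below $\Lambda$.
\end{lemma}
\begin{proof}
In each case we take the larger $\gamma$. For a composition, the inner ranking serves as input for the outer one. For a sum we use $\oplus$.

For a product of spaces with rankings $R,R'<\Omega_n$, where $n>0$, we attach a list of pairs $(s,t)$ of bad sequences to each bad sequence in the product. The list starts as $(\langle\rangle,\langle\rangle)$. Each possible next entry $(x,y)$ has a pair in the list for which $s\cat x$ and $t\cat y$ are bad. When $(x,y)$ is appended, we replace such a pair by $(s\cat x,t)$ and $(s,t\cat y)$, which preserves this property. The rank is the natural sum of the ordinals $\psi_n(R(s)\oplus R'(t))$ over the list.
\end{proof}

Let $\mu W(X)$ be generated by the terms $\circ w$ with $w\in W(X+\mu W(X))$. The labels of $w$ in the second summand are the \emph{children} of $\circ w$. We put $\circ w\leq\circ w'$ if we have $w\leq w'$, or if $\circ w\leq s$ holds for a child $s$ of $\circ w'$. This defines a construction $\mu W$.

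\begin{theorem}\label{thm:fix}
If $W$ is bounded below $\Lambda$, then so is $\mu W$.
\end{theorem}
\begin{proof}
Given $X$, pick $n>0$ such that all ranks in $Q$ and $X$ lie below $\Omega_n$. Consider a bad sequence $\vec t=(t_0,\dots,t_{k-1})$ in $\mu W(X)$. Suppose that $s_0,\dots,s_l$ is bad, where $s_j$ is a child of $t_{i_j}$ and $i_0<\dots<i_l$. Then
\[
(t_0,\dots,t_{i_0-1},s_0,\dots,s_l)
\]
is bad and has fewer symbols $\circ$ than $\vec t$. We say that it is \emph{derived} from $\vec t$.

Let $Y$ consist of the triples $(\vec t,s,\phi)$ where $\vec t$ is bad, $s$ is a child of its last entry, and $\phi$ maps the sequences derived from $\vec t$ into $\Omega_{n+1}$ and decreases under proper extensions. Declare that $(\vec t,s,\phi)\leq(\vec t',s',\phi')$ fails precisely if $\vec t'$ properly extends $\vec t$ and we have $\phi\subseteq\phi'$ and $s\not\leq s'$. A non-empty bad sequence in $Y$ determines a derived sequence. We rank it by the value of its last $\phi$ on that sequence. The empty sequence gets rank $\Omega_{n+1}$.

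The assumption yields $\gamma<\Lambda$ and a ranking $\rho$ of $W(X+Y)$, say with values below $\Omega_m$ for $m>0$. The ranking $\pi=\psi_m\circ\rho$ has additively principal values.

By recursion on the number of symbols $\circ$, we define $a(\vec t)$ and $\vartheta(\vec t)=\psi_n a(\vec t)$. At the same time we show
\begin{enumerate}[label=(\arabic*)]
\item $a(\vec t)\in\Hu_{a(\vec t)}(K(\vec t))$ and $a(\vec t)<\gamma+\Omega_{m+1}$,
\item $a(\vec t)<a(\vec t^-)$, where $\vec t^-$ omits the last entry of a non-empty $\vec t$.
\end{enumerate}
By induction, $\vartheta$ decreases under extensions among the sequences that are already treated. Write $t_i=\circ w_i$. In $w_i$ we replace each child $s$ by the triple $((t_0,\dots,t_i),s,\phi)$, where $\phi$ is a restriction of $\vartheta$. Labels in different entries compare as before. So we obtain a bad sequence $\vec w$ in $W(X+Y)$. Now put
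\[
b(\vec t)=\max(\{\gamma\}\cup\{a(\vec u)\mid\vec u\text{ is derived from }\vec t\}),\qquad a(\vec t)=b(\vec t)+\pi(\vec w).
\]
The non-empty bad sequences of $Y$-labels in $\vec w$ have ranks $\vartheta(\vec u)$ with $\vec u$ derived from $\vec t$. In view of $a(\vec u)<a(\vec t)$ we obtain~(1).

Towards~(2), we claim $a(\vec u)<a(\vec t^-)$ for each $\vec u$ derived from $\vec t$. This is immediate if $\vec u$ is derived from $\vec t^-$. Otherwise $\vec u^-$ is equal to $\vec t^-$ or derived from it. Then the induction hypothesis gives $a(\vec u)<a(\vec u^-)\leq a(\vec t^-)$. Hence we have $b(\vec t)<a(\vec t^-)=b(\vec t^-)+\pi(\vec w^-)$. As $\pi(\vec w^-)$ is principal and exceeds $\pi(\vec w)$, claim~(2) follows.

So $\vartheta$ is a ranking as required, with $\gamma+\Omega_{m+1}$ in the place of $\gamma$.
\end{proof}

Taking $W(X)=1+X\times X$, we see that finite words under subword embedding are bounded. The main application is the following.

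\begin{corollary}\label{cor:gap}
Let $W$ be bounded below $\Lambda$, and let $Z$ be a space. Consider a family of finite rooted trees. Their vertices, called pieces, have orders in $\{0,\dots,k\}$ and form a space $(\mathcal P,\sqsubseteq)$, in which related pieces have equal order. Assume the following:
\begin{enumerate}[label=(\roman*)]
\item Let $C$ be a descendant of $A$ of the same order, such that all pieces strictly between them have larger order. Then $B\sqsubseteq C$ entails $B\sqsubseteq A$.
\item Each piece $A$ has a code $w_A\in W(Z+\mathcal P)$, whose labels in $\mathcal P$ are children of $A$, such that $w_A\leq w_B$ entails $A\sqsubseteq B$.
\end{enumerate}
Then there are codes $c_A\in T(Z)$ such that $c_A\leq c_B$ entails $A\sqsubseteq B$. Here $T$ is bounded below $\Lambda$ and depends on $W$ and $k$ only. The code $c_A$ uses only those elements of $Q$ and $Z$ that occur in the given codes of $A$ and its descendants.
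\end{corollary}
\begin{proof}
Put $T_{k+1}=W$ and $T_j(X)=T_{j+1}(X+\mu T_{j+1}(X))$. By downward induction on $j$, we code each $A$ in $T_j(Z+\mathcal P_{<j})$. The pieces that occur as labels will be descendants of order below $j$ that are reached through pieces of order at least $j$.

In the step, we recursively replace each label $C$ of order $j$ by the term $t_C=\circ w$, where $w$ is the new code of $C$. An induction on terms shows that $t_B\leq t_C$ entails $B\sqsubseteq C$. For the first clause in the definition of $\mu$ we use the claim for $j+1$, and for the second we use~(i). So the new codes are as required. Take $T=T_0$.
\end{proof}

\section{Tangles and Linked Trees}\label{sect:trees}

Our next aim is to produce trees that satisfy condition~(i) of the corollary. We consider a finite set $E$ with an \emph{order function} $\lambda$ of one of two kinds:
\begin{itemize}
\item[(G)] The set $E$ consists of the edges of a graph. We put $\lambda(X)=|\partial X|$, where $\partial X$ is the set of vertices incident with both $X$ and $E\setminus X$. Two edges are adjacent in $X$ if they share a vertex outside $\partial X$.
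\item[(N)] The set $E$ consists of the vertices of a connected multigraph, with the usual adjacency. Here $\lambda(X)$ is the number of edges that leave $X$.
\end{itemize}
In both cases $\lambda$ is symmetric and submodular. Hence it is also \emph{posimodular}, that is, $\lambda(X\setminus Y)+\lambda(Y\setminus X)\leq\lambda(X)+\lambda(Y)$. Adjacency defines connected sets and components. Each $Y$ has a set $N(Y)\subseteq E\setminus Y$ of size at most $\lambda(Y)$ that meets every connected set which meets both $Y$ and $E\setminus Y$.

A \emph{tangle} of order $\theta$ declares one side of each partition of order below $\theta$ to be \emph{small} and the other to be \emph{big}. It is required that singletons are small and that no three small sets cover $E$. Subsets of small sets and unions of two small sets are small, provided that their order is below $\theta$. A small set is \emph{linked} if it has no small superset of smaller order.

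In each application, $\theta$ is chosen large compared to all quantities that are called \emph{bounded} in the analysis of a single tangle.

\begin{lemma}\label{lem:tangle}
The following holds for any tangle.
\begin{enumerate}[label=(\alph*)]
\item If $Y$ has small supersets, then those of least order include a largest and a smallest one. The latter, called the \emph{closure} of $Y$, is linked and lies in every linked superset of $Y$. Each of its components meets $Y$.
\item The connected small sets of order at most $k$ that contain a given element $y$ lie in one small set, whose order is bounded in terms of $k$.
\item Let $P$ be linked. Let $\sigma$ be a family of disjoint sets, each of which is linked or contained in $P$. Then there is a linked $P'\subseteq P$ such that $S\setminus P'$ is linked for all $S\in\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part~(a) follows from submodularity, as the removal of a component does not increase the order.

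Part~(b) is the usual argument for important separators~\cite{Marx}. Consider one of the sets $X$ in question. Starting with $Y_0=\{y\}$, let $Y_i'$ be the largest small superset of $Y_i$ that has least order. Unless $X\subseteq Y_i'$ holds, add an element of $X\cap N(Y_i')$ to obtain $Y_{i+1}$. By submodularity, $X\cup Y_i'$ remains inside a small set of order at most $k$. The orders $\lambda(Y'_i)\leq k$ increase strictly. So boundedly many sets can result, and we take their union.

For~(c), consider the sets $P'\subseteq P$ that contain all members of $\sigma$ that are not linked. Choose one that minimizes $\lambda(P')+\sum_S\lambda(S\setminus P')$. If the closure $X\subseteq P$ of $P'$ had smaller order than $P'$, we could replace $P'$ by $X$. If the closure $X\subseteq S$ of some $S\setminus P'$ had smaller order, we could replace $P'$ by $P'\setminus X$. In both cases, posimodularity shows that no other summand increases.
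\end{proof}

We need two known results. The first is duality (\cite[Section~3]{GM10}, in the form given in~\cite{Gro}). Let $\mathcal A$ contain all singletons and be closed under subsets. Suppose that each tangle of order $\theta$ has a big set in $\mathcal A$. Then there is a partition of $E$ into members of $\mathcal A$, indexed by the leaves of a cubic tree, such that each edge of the tree displays a partition of order below $\theta$.

The second result is \cite[Theorem~2.1]{GGW}. An integer-valued symmetric submodular function has a branch-decomposition of optimal width with the following property: for nested displayed sets $C\subseteq A$, each $X$ with $C\subseteq X\subseteq A$ has at least the least order that occurs on the path between them. We also call such trees \emph{linked}.

\begin{theorem}\label{thm:tree}
Fix $r\in E$, and assume that singletons have order below $\theta$. Each tangle $\tau$ of order $\theta$ has a big set $A_\tau\not\ni r$ such that the following holds.
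\begin{enumerate}[label=(\alph*)]
\item If $\{r\}$ is not linked for $\tau$, we have $\lambda(A_\tau)<\lambda(\{r\})$. In case~(N), the set $E\setminus A_\tau$ is connected.
\item For each $\tau$, let $\sigma_\tau$ be a family of disjoint linked sets, which is empty if $\{r\}$ is not linked. Then there is a linked rooted tree of pieces $A\subseteq E$ with $\lambda(A)<3\theta$ and root $E\setminus\{r\}$. Each piece has at most one element, or is the disjoint union of its two children, or is a set $A_\tau$ with children $S\cap A_\tau$ for $S\in\sigma_\tau$.
\end{enumerate}
\end{theorem}
\begin{proof}
Add an improper tangle $\tau_r$, whose big sets are those of order below $\theta$ that contain $r$. Give the elements of $E$ tiny positive weights with distinct subset sums. Let $\lambda'(X)$ be $\lambda(X)$ plus the weight of the side that avoids $r$. This function is symmetric and submodular. For $\tau\neq\tau'$, let $D(\tau,\tau')\not\ni r$ be the set with least $\lambda'$ that is big for one of the tangles and small for the other.

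These sets form a laminar family $\mathcal D$. Indeed, suppose that $D,D'$ cross, with $\lambda'(D)<\lambda'(D')$. Then one side $Y$ of $D$ is big for both tangles that define $D'$. So $\lambda'$ exceeds $\lambda'(D')$ on $Y\cap D'$ and on $Y\setminus D'$. By submodularity, $D'$ splits $E\setminus Y$ into two parts on which $\lambda'$ is below $\lambda'(D)$. One of these distinguishes the tangles that define $D$, which is impossible.

If $\{r\}$ is not linked for $\tau$, put $A_\tau=D(\tau,\tau_r)$. Otherwise let $A_\tau$ be the smallest $\tau$-big member of $\mathcal D$. We claim that $A_\tau=D(\tau,\tau^*)$ holds for some $\tau^*$. In the second case, write $A_\tau=D(\tau_1,\tau^*)$, where $A_\tau$ is $\tau_1$-big. If $D(\tau,\tau^*)$ differs from $A_\tau$, it has smaller $\lambda'$ and hence distinguishes $\tau$ from $\tau_1$. Then $D(\tau,\tau_1)$ has smaller $\lambda'$ as well. By laminarity it is a proper subset of $A_\tau$. So it is $\tau_1$-big and distinguishes $\tau_1$ from $\tau^*$, a contradiction.

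Part~(a) follows. If $E\setminus A_\tau$ were disconnected in case~(N), its $\tau^*$-big component would have smaller order. We also learn that $A=A_\tau$ cannot be split into two parts of smaller order. By sub- and posimodularity, each $X$ satisfies
\begin{equation}\tag{$*$}
\lambda(X\cup A)\leq\lambda(X)\quad\text{or}\quad\lambda(X\setminus A)\leq\lambda(X).
\end{equation}
The second alternative holds whenever $X$ is $\tau$-small.

Next, suppose that $S\in\sigma_\tau$ and $A_\tau$ are big for $\tau'$. We show $A_{\tau'}\subseteq S\cap A_\tau$. The set $A_{\tau'}$ is $\tau$-small. If $\{r\}$ is not linked for $\tau'$, this holds because it is linked for $\tau$. Otherwise we have $A_{\tau'}\subseteq D(\tau,\tau')\subsetneq A_\tau$. So laminarity gives $A_{\tau'}\subsetneq A_\tau$. As $S$ is linked, we have $\lambda(A_{\tau'}\cup S)\geq\lambda(S)$ and thus $\lambda(A_{\tau'}\cap S)\leq\lambda(A_{\tau'})$. The minimality of $\lambda'$ forces $A_{\tau'}\subseteq S$.

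We build the tree from the root. Suppose that we have reached $M=S\cap A_\tau$, so that $\lambda(M)<2\theta$. Consider the maximal sets $A_{\tau'}$ for the tangles $\tau'$ from the previous paragraph. They are disjoint subsets of $M$. For $M=E\setminus\{r\}$ we take all tangles instead. Apply duality to the family of singletons and subsets of these sets, of $E\setminus S$ and of $E\setminus A_\tau$. Each such $\tau'$ points to a leaf of the resulting tree, whose part lies in $A_{\tau'}$. By~($*$) we can move all of $A_{\tau'}$ into that leaf without increasing any order.

Now intersect with $M$. We get a branch-decomposition of width below $3\theta$, for the function in which $E\setminus M$ and the sets $A_{\tau'}$ count as single elements. Replace it by a linked one, root it at $E\setminus M$, and continue below the leaves $A_{\tau'}$.

To see that the whole tree is linked, take a counterexample $C\subseteq X\subseteq A'$ with a shortest path. If the path lies in one of the branch-decompositions, ($*$) lets us assume that $X$ splits no leaf, a contradiction. Otherwise the path has a step from $A=A_\tau$ to $S\cap A$. In view of $\lambda(X)<\lambda(A)$, the set $X$ does not distinguish $\tau$ from $\tau^*$.

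If $X$ is big for both, we have $\lambda(X\cap A)\geq\lambda(A)$. Then $X\cup A$ is a counterexample between $A$ and $A'$. If $X$ is small for both, we have $\lambda(X\cup A)\geq\lambda(A)$. Since $S$ is linked, we get $\lambda(X\cap A\cap S)\leq\lambda(X\cap A)\leq\lambda(X)$. This is a counterexample between $C$ and $S\cap A$.
\end{proof}

\section{Nets, Frames and Zones}\label{sect:nets}

Minors of graphs on surfaces are most easily composed in terms of medial graphs. The present section sets up this language. By genus we always mean Euler genus.

A \emph{box} is a disc with an even, positive number of \emph{ports}, its \emph{degree}. The ports are numbered along the boundary. The \emph{corners} between them are coloured alternately, with black after the first port. A \emph{net} consists of finitely many boxes, finitely many numbered \emph{ends}, and a pairing of all ports and ends by \emph{wires}. It is \emph{closed} if it has no ends.

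To \emph{smooth} a box, we remove it and join its wires according to a non-crossing perfect matching of its ports. Closed loops are discarded. For nets with labelled boxes, $H\leq G$ means that $H$ arises from $G$ if we smooth some boxes and replace the labels $x'$ of the others by labels $x\leq x'$. Ports and ends keep their numbers. This relation is preserved when we glue nets along their ends in a fixed pattern.

Thicken each wire to a band that joins black side to black side. This gives the \emph{ribbon surface}. Capping its boundary circles by discs, the \emph{faces}, gives the surface of the net. One should think of the black faces as vertices, and of a box of degree $2k$ as an edge with $k$ ends. The boxes of a connected closed net form an instance of~(N), and each set of boxes is a net whose ends are the leaving wires.

\begin{lemma}\label{lem:menger}
Let $C\subseteq A$ be sets of boxes of order $k$, such that no set between them has smaller order. For a suitable numbering of its ends, $C$ arises from $A$ by smoothing.
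\end{lemma}
\begin{proof}
Menger's theorem gives $k$ wire-disjoint paths from $C$ to the ends of $A$. Direct them, and direct the other wires at boxes of $A\setminus C$ along cycles. Each of these boxes has as many incoming as outgoing ports. Smooth it by repeatedly pairing two neighbouring ports of opposite direction.
\end{proof}

A boundary circle that contains ends is a \emph{cuff}. The ends divide it into \emph{arcs}.

\begin{definition}
A \emph{surface net} is a connected net with at least one box and one end, in which all degrees are at most six. Some boxes are \emph{cuff boxes}. They have a label in a space $X$ and a marked corner on an arc. The others are \emph{area boxes} and have a label in $Q$. We require the following:
\begin{enumerate}[label=(N\arabic*)]
\item If a set of boxes contains a cuff box $e$, at least $\deg e$ wires leave it.
\item If a set of area boxes contains $e$, at least $\deg e$ wires leave it.
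\end{enumerate}
The cuffs are ordered and directed, and the ends are numbered along them. An orientable surface carries an orientation that induces these directions.
\end{definition}

The \emph{letter} of a cuff box consists of its label, its degree, its marked corner and the direction in which the cuff passes that corner. The letter of an area box consists of its label, its degree and a sign, which compares its port numbering with the orientation. On a non-orientable surface, an area box has the letters with both signs. Letters form finite sums of copies of $X$ and $Q$, so they are ranked. For a bad sequence $s$ of letters, the \emph{alphabet} $s$ is the set of letters $x$ for which $s\cat x$ is bad.

A \emph{type} $\chi$ specifies the surface, the cuffs with their ends and colours, one area alphabet, and a list of cuff alphabets for each arc. The space $\Ne_\chi$ consists of the surface nets with these data. This means that all area letters lie in the area alphabet, and that the cuff boxes on each arc are divided into consecutive \emph{rows} with letters from the listed alphabets. A type is \emph{plain} if each arc has one row, with the alphabet given by the empty sequence. In this case $\Ne_\chi$ is a construction in $X$.

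Let $g$ be the genus and $c$ the number of cuffs, and let $s_1,\dots,s_m$ be the cuff alphabets. Let $b_0$ and $b_1$ count the ends on the first cuff and on the other cuffs. If all ranks lie below $\Omega_n$, where $n>0$, we put
\[
\|\chi\|=\psi_{n+1}(\omega\cdot g+c)+\bigoplus_i\psi_n r(s_i)+\omega\cdot b_1+b_0.
\]
So types are compared lexicographically by $g$, $c$, the multiset of ranks, $b_1$ and $b_0$.

The following objects will be the interface between different levels of the argument.

\begin{definition}
A \emph{frame} of size $b$ with area alphabet $s$ is a closed net with degrees at most six, drawn in a surface of genus at most $b$. It has at most $b$ numbered \emph{special} boxes and at most $b$ disjoint \emph{rings}. A ring is a set of boxes with one marked corner each, where these corners lie on one boundary circle and are cyclically ordered by it. Each ring and each component contains a special box.

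Non-special ring boxes have labels in $X$. The other non-special boxes have labels in $Q$ and letters in the alphabet $s$. Conditions (N1) and (N2) hold for sets of non-special boxes, with ring boxes as cuff boxes.
\end{definition}

\begin{lemma}\label{lem:frame}
Frames of size $b$ with area alphabet $s$ can be coded in a finite sum of products of spaces $\Ne_\chi(X+\dots+X)$, with plain types of area alphabet $s$, so that the following holds. An inequality between the codes of $\Phi$ and $\Phi'$ yields $\Phi\leq\Phi'$ by a smoothing that matches the special boxes and maps each ring into the corresponding ring, preserving the cyclic order. Each component of $\Phi$ is thereby drawn in the surface of a component of $\Phi'$ in such a way that all its faces are discs.
\end{lemma}
\begin{proof}
Remove the special boxes. What remains are boundedly many surface nets, since each ring circle leads to a special box. To the label of each ring box we add its ring, its marked corner and the direction of the ring. The code consists of these nets, the gluing pattern and the genus of each component.

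An inequality of codes yields a smoothing. It draws each component of $\Phi$ in a surface of its own genus, so that all faces are discs. The face of a ring in $\Phi'$ lies inside a face of $\Phi$. The latter contains the marked corners of the corresponding ring of $\Phi$. These corners thus occur in the same cyclic order around both discs, and the labels fix the direction.
\end{proof}

Now consider a connected closed net with surface $\Sigma$ and a tangle of large order. A \emph{fence} is a connected subgraph of the dual graph, of bounded \emph{length} (number of edges). Exactly one of its regions contains a big set of boxes. The complement of this region is the \emph{hull}, which we also view as a set of boxes. The fence is \emph{essential} if the big region has smaller genus than $\Sigma$. Otherwise the hull has a neighbourhood that is a disc. We need two simple facts.
\begin{itemize}
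\item If two hulls meet, then the fences meet or one hull contains the other. This holds because each of two disjoint fences lies in a single region of the other.
\item If no fence of length at most $k$ is essential, then each connected small set of order at most $k$ lies in the hull of a dual cycle within its cut. To see this, decompose the cut into cycles. The set is the symmetric difference of their hulls, and none of the cycles separates it.
\end{itemize}
Two boxes are \emph{$k$-close} if they lie in the hull of a fence of length at most $k$. A box is \emph{within reach $k$} of a face $f$ if it lies in the hull of such a fence through $f$.

Fix a face $f$ and a bounded $d\geq6$, and assume that no fence of length at most $2d$ is essential. The \emph{height} of a face is its dual distance from $f$. The dual graph is bipartite, so each wire lies between heights $j-1$ and $j$ for some $j$, its \emph{level}. Wires of level below $d$ are \emph{low}. Each box has a \emph{level smoothing}, which joins ports of equal level: pair the ports at a highest corner and repeat.

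Choose a breadth-first tree $T$ on the faces of height at most $d$. Each wire of level $t\leq d$ outside $T$ closes a fundamental cycle. Its hull is a \emph{lens} with \emph{top} $t$, and the wire is its \emph{own wire}. If the lowest face on the cycle has height $a$, the cycle crosses two wires of each level in $(a,t]$. Lenses are connected, and they are nested or disjoint as sets of boxes. A box is \emph{outer} if it lies in no lens. The own wire of a maximal lens leads to an outer box, since it bounds no other lens.

An \emph{item} is a maximal lens with top $d$, or an outer box that has a low wire, together with the maximal lenses whose own wires are low and end in that box. So each maximal lens belongs to exactly one item.

\begin{lemma}\label{lem:zone}
In this situation the following holds.
\begin{enumerate}[label=(\alph*)]
\item A cut that consists of wires of level at most $d$ does not separate two outer boxes. Boxes within reach $d$ of $f$ lie in lenses.
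\item Each maximal lens is linked, or lies in a connected small set of order below $2d$ that contains all boxes at $f$.
\item Assume that no outer box of degree above six has a wire of level at most $d$. Contract the items and delete the low wires. Then the items become boxes of degree two or four. Each has one corner on a common face, whose wires have level $d$.

For some $k<d$, the low wires can be cut so that each item lies in a net, its \emph{wedge}, with $k$ further left ends and $k$ further right ends. The right ends of each wedge are joined to the left ends of the next one around that face. Each smoothing of the contracted item is realized by a smoothing of the wedge that joins the $i$-th left end to the $i$-th right end.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Such a cut is a sum of fundamental cycles. So one of its sides is a symmetric difference of lenses. For the hull of a fence through $f$ of length at most $d$, boundedly many lenses are involved. Their symmetric difference is then small, and so it is the hull.

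(b) Suppose that a maximal lens $L$, with heights $a$ and $t$ as above, is not linked. Its closure is connected. So $L$ lies in the hull of a cycle $C$ of length below $2(t-a)$. If $f$ lies strictly inside $C$, this hull is as required. Otherwise $C$ meets the path in $T$ from $L$ down to $f$, at a height of at most $a$.

The cycle $C$ also reaches height $t$. For if it stays at heights at most $d$, its hull contains no outer box by the proof of~(a). Then $C$ crosses the own wire of $L$. So $C$ has length at least $2(t-a)$, a contradiction.

(c) By the proof of~(a), an outer box has a corner of height above $d$. If it has a low wire, its corners must thus have heights $d+1,d,d-1,d-2,d-1,d$. So in each contracted item the low ports are consecutive, and two or four ports are not low.

After the contraction, all low wires belong to $T$. They form a tree on the remaining faces of height below $d$, because a path in $T$ cannot enter and leave the interior of a lens. Deleting them merges these faces into one disc, in which the low wires are disjoint chords.

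Let $f_0$ be the lowest of these faces. Each wire on the boundary of the disc borders a face of height $d-1$. Join it to a point of $f_0$ along the path in $T$, by arcs that are otherwise disjoint. Each arc crosses one chord of each level between the height of $f_0$ and $d$, which determines $k$. The arcs cut the disc into sectors, one for each corner on its boundary. Chords simply pass through sectors without low ports. The wedge of an item consists of the item and the wire segments in its sector.

Smooth all boxes in lenses by level. In an outer box, pair the two low ports and use the prescribed matching on the others. Each of the $k$ levels occurs exactly once on the left and once on the right, so the ends are joined as claimed. Level $d$ occurs twice on a lens with top $d$, so its two remaining ports are joined as well.
\end{proof}

\section{Ranking the Nets on a Surface}\label{sect:surface}

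The aim of this section is to bound the spaces $\Ne_\chi$. We rely on the following result. It is a weak form of \cite[(6.1)]{GM7}, as our hypothesis~(i) is stronger than the one given there (compare also~\cite[(3.2)]{GM12}). A closed curve is \emph{normal} for a drawn graph if it meets the graph in vertices only. Its length is the number of visits to vertices.

\begin{theorem}[Robertson and Seymour]\label{thm:paths}
Let $F$ arise from a closed connected surface $\Sigma$ by removing at least three open discs with disjoint closures. For each $k$ there is a $\nu$ with the following property. Let a graph $\Gamma$ in $F$ meet the boundary in at most $k$ vertices, the terminals, and nowhere else. Assume that
\begin{enumerate}[label=(\roman*)]
\item each normal closed curve of length below $\nu$ lies in a disc in $\Sigma$ that meets at most one of the removed discs,
\item each simple normal closed curve that surrounds a single boundary circle has length at least the number of terminals on that circle.
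\end{enumerate}
Let $M$ be a forest in $F$ that meets the boundary in terminals only. After a homeomorphism of $F$ that fixes the boundary, $M$ joins the same pairs of terminals as some forest in $\Gamma$, and it does so by homotopic paths.
\end{theorem}

For a surface net $G$, we form a closed net $\hat G$ by placing a new box, a \emph{pin}, into each cuff and joining it to the ends. The arcs become faces with exactly one pin corner each. Pins carry distinct labels of their own. The first pin is the \emph{root} $r$.

\begin{proposition}\label{prop:local}
Consider $H\in\Ne_\chi$, where $\chi$ has area alphabet $s$. The nets $G\in\Ne_\chi$ with $H\not\leq G$ have trees that satisfy the hypotheses of Corollary~\ref{cor:gap}, such that $\sqsubseteq$ between their roots entails $\leq$ between the nets. Here we have
\[
Z=X+\Ne_{\chi_1}+\dots+\Ne_{\chi_m},
\]
for types $\chi_i$ with area alphabet $s$ and $\|\chi_i\|<\|\chi\|$ that involve only labels from $\chi$ and $H$. The construction $W$ is formed by sums, products and compositions from the identity, finite spaces, $Q$ and constructions $\Ne_{\chi'}$, where $\chi'$ is plain with area alphabet $s\cat q$ for an area letter $q$ of $H$.
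\end{proposition}
\begin{proof}
Let $b$ be two more than the number of pins and area boxes of $\hat H$. Take $\nu$ from Theorem~\ref{thm:paths}, for $b$ discs and as many terminals as $\hat H$ has black corners. Let $\ell$ be $2\nu+12$ plus the sum of all degrees in $\hat H$. Finally, let $\theta$ be large in terms of these data.

We apply Theorem~\ref{thm:tree} to $\hat G$, with $\leq$ as the relation $\sqsubseteq$. Number the ends of the pieces from the root down, using Lemma~\ref{lem:menger} wherever condition~(i) of the corollary applies. Then this condition holds. Empty pieces, single boxes and pieces with two children are coded by their gluing pattern and their constituents. It remains to choose $\sigma_\tau$ and to code $A=A_\tau$ for each tangle $\tau$. We use the first of the following cases that applies.

\emph{Case 0: The root is not linked.} Put $U=\emptyset$.

\emph{Case 1: A fence of length at most $4\ell\cdot 9^b$ is essential.} Let $U$ be the closure of its hull.

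\emph{Case 2: Two pins are $\ell$-close.} Let $U$ be the closure of a hull that witnesses this.

\emph{Case 3: Some other pin $p$ is not linked.} Let $U$ be the closure of $\{p\}$.

If none of this applies, we try to enlarge each set $Y=\{p\}$, for a pin $p$, by cuff boxes. We demand that $Y$ remains linked and that its order is the sum of its degrees. Go through the rows at $p$ one after the other. If the corresponding row of $H$ has letters $x_1,\dots,x_n$, choose $e_i$ as the first box after $e_{i-1}$ that has a letter $\geq x_i$ and can be added. A box that is passed in this search in spite of a suitable letter is \emph{rejected}.

\emph{Case 4: The search fails in some row.} A rejected box $e$ lies in a small set $X'\supseteq Y$ of order below $\lambda(Y)+\deg e$. If the component of $e$ in $X'$ avoids $Y$, its order is below $\deg e$, and then it contains a pin by~(N1). So by Lemma~\ref{lem:tangle}(b), the chosen and rejected boxes of the row have a closure $U$ of bounded order. The chosen boxes divide the rest of the row into segments. Each segment has no letter $\geq x_i$, for some $i$, and hence has an alphabet of smaller rank.

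In these five cases put $\sigma_\tau=\{U\}$, or $\sigma_\tau=\emptyset$ in Case~0. Remove the pins and the boxes in $U$ and outside $A$. In Cases~1 and~2, also cut the wires that cross the fence. The remaining components $G'$ are surface nets, since (N1) and (N2) are inherited and the boundary circle through a marked corner leads to an end. The piece $A$ is glued from these nets, some pins and the child $U\cap A$, in one of finitely many patterns. We must assign smaller types.

The ribbon surface of $G'$ lies in the surface $\Sigma$ of $G$. If its genus is smaller, as always in Case~1, we take a plain type. Otherwise its complement in $\Sigma$ consists of discs. Each disc that is bounded by a cuff contains a pin. Indeed, the complement of $A$ is connected and contains the root. Also, each component of $U$ contains a pin, a box in the hull from Case~2, or a box of the row from Case~4, whose marked face is incident with a pin. So the number of cuffs does not grow, and it drops in Case~2. Whenever it drops, we take a plain type.

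Now assume that it does not drop. Then each of these discs contains exactly one pin, and the cuffs inherit their order and direction. Consider a row other than the one from Case~4, on a face $\varphi$ at the pin $p$. We claim that the boundary of $\varphi$ is intact between any two boxes $e,e'$ of this row that lie in $G'$.

If not, a removed box $u$ occurs between them. Within the removed boxes, $u$ is connected to $p$ or to a box of the row from Case~4, whose marked face is then incident with $p$. Using that face if necessary, we close this connection by a chord of $\varphi$ that separates $e$ from $e'$. The resulting closed curve lies in the disc of $p$ and avoids $G'$. So it separates $e$ from $e'$ in $\Sigma$, although $G'$ is connected.

Hence such rows are never split. In Case~4, one alphabet is replaced by finitely many of smaller rank. In Case~3, the number $b_1$ drops. In Case~0 it does not grow, while $b_0$ drops by Theorem~\ref{thm:tree}(a). Finitely many types occur in total.

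If Case~4 does not apply either, we go through the area boxes of $H$. For each of them, with letter $q$ say, we look for an area box of $G$ with a letter $\geq q$ that is not $\ell$-close to a pin or to a box chosen before. We then look for two more such boxes, with arbitrary letters. The pins and the chosen boxes are called \emph{centres}.

\emph{Case 5: This search fails at a letter $q$.} Then all pins, cuff boxes and area boxes with a letter $\geq q$ are $\ell$-close to centres. For each centre, take a fence of length at most $\ell$ whose hull contains it and has as many boxes as possible. Pick a face on this fence. By the first fact on hulls, all boxes that are $\ell$-close to the centre are within reach $d=2\ell$ of the face.

Suppose that some box is within reach $4d$ of two of these faces. Then one of them lies in the hull of a fence of length at most $8d$ through the other. We drop it and replace $d$ by $9d$. After fewer than $b$ steps no such box is left.

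Apply Lemma~\ref{lem:zone} at each remaining face. The lenses and the boxes with wires of level at most $d$ are within reach $4d$, so the constructions do not interfere. All boxes that are $\ell$-close to centres lie in lenses. Some box lies in no lens, which also shows that the search cannot fail at the last two steps.

By Lemmas~\ref{lem:zone}(b) and~\ref{lem:tangle}, there is a linked set $P'$ of bounded order such that $L\setminus P'$ is linked for each maximal lens $L$. These sets and $P'$ form $\sigma_\tau$. Call a box \emph{hidden} if it lies in $P'$ or outside $A$.

Contract all items and delete the low wires. The items at each face form a ring, and the other boxes have letters in the alphabet $s\cat q$. We declare special one box of each ring, one outer box, and each box or item that is incident with a wire between a hidden box and one that is not hidden. The resulting net is connected, by Lemma~\ref{lem:zone}(a) and because each ring lies on one circle.

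We check that it is a frame. Condition~(N2) is inherited. If a set of non-special boxes contains a ring box, the ring circle leaves it by two wires of level $d$. Suppose that these are the only leaving wires, and that the set contains an item of degree four. In $\hat G$ we then get a cut of wires with level at most $d$, which separates the outer box of that item from the special one. This contradicts Lemma~\ref{lem:zone}(a). So (N1) holds.

Items are connected. Hence a non-special item is entirely hidden or not hidden at all. In the second case we label it by the gluing pattern of its wedge, the label of its outer box, and its at most two lenses, which are children of $A$. In the first case we label it by the wiring of its wedge only. The code of $A$ consists of the code of this frame, the child $P'\cap A$, the boxes and children within the special boxes, and the pattern in which all of these are glued.

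Given an inequality of codes, Lemmas~\ref{lem:frame} and~\ref{lem:zone}(c) lift the smoothing of the frame to the wedges. The cyclic order ensures that consecutive wedges are joined correctly. Hidden and other boxes meet at special boxes only, and these are not smoothed. So the smoothing restricts to the part that is not hidden, and we obtain the inequality between the pieces.

Finally, assume that all searches succeed. We derive $H\leq G$, against our assumption. A \emph{cluster} is a pin with its chosen cuff boxes, joined to it by disjoint arcs in the marked faces, or a chosen area box for a letter of $H$. Each cluster is linked, and its order is the sum of its degrees. For an area box $e$ this is seen as follows. A connected small set of order below $\deg e$ that contains $e$ would contain a pin or cuff box, by~(N2). Then $e$ would be $\ell$-close to a pin.

View the clusters as boxes and remove them from $\Sigma$. Also remove a small disc in a white face at each of the two additional boxes. Let $\Gamma$ have a vertex in each black face, and an edge or triangle in each remaining box of degree four or six. No face has two corners on clusters, as these are linked and far apart. So we can place the vertices of the faces at clusters on the boundary, as terminals.

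Consider a normal closed curve of length below $\nu$. It follows a dual walk of length below $2\nu$. Add the cycles around the boxes of any cluster or additional box that meets a visited face. Since Cases~1 and~2 do not apply and the chosen boxes are far apart, we get an inessential fence whose hull contains at most one of them. The curve can be pushed into a neighbourhood of this hull, which gives~(i). If a short curve surrounds a single cluster, the side of that cluster is thus small. Then~(ii) holds since the cluster is linked.

The letters agree except for their labels. So a homeomorphism carries $\hat H$ into $\Sigma$ and maps its clusters, port by port, to those of $G$. Let $M$ consist of a star in each black face of $\hat H$. Theorem~\ref{thm:paths} yields a forest $M'\subseteq\Gamma$. Smooth each box outside the clusters so that exactly those black corners are joined that $M'$ joins within that box. The new wires follow the boundary of a neighbourhood of $M'$. Since $M'$ and $M$ are homotopic up to a homeomorphism, they pair the ports as in $\hat H$.
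\end{proof}

We can now show the central estimate. Only the area alphabet contributes multiples of $\Om$.

\begin{theorem}\label{thm:surface}
Let $\chi$ be plain with area alphabet $s$, and put $\delta=\psi_\omega(r(s)+1)$. Then $\Ne_\chi$ is bounded below $\delta+\Om$, with the labels in $s$ as parameters. If we take $Q=X$ and $s=\langle\rangle$, we obtain a construction in $X$ that is bounded below $\Om^2$.
\end{theorem}
\begin{proof}
We argue by induction on $r(s)$. Fix $X$, and let $n>0$ be such that all ranks lie below $\Omega_n$. For each type $\chi$ with area alphabet $s$, plain or not, put
\[
\gamma_\chi=\delta+\psi_{n+2}\|\chi\|<\delta+\Omega_{n+3}.
\]
Let $K(\chi,\vec G)$ be defined like $K(\vec G)$, with the labels in $\chi$ added. By side induction on $\|\chi\|$, we construct a ranking $R$ of $\Ne_\chi$ with
\[
R(\langle\rangle)=\psi_n\gamma_\chi\qquad\text{and}\qquad R(\vec G)\in\Hu_{\gamma_\chi+1}(K(\chi,\vec G)).
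\]

Consider the bad sequences $H\cat\vec G$ with a given first entry. Proposition~\ref{prop:local} and Corollary~\ref{cor:gap} turn $\vec G$ into a bad sequence $\vec c$ in $T(Z)$. We have $\psi_\omega(r(s\cat q)+1)+\Om\leq\delta$. So the main induction hypothesis shows that $T$ is bounded below $\delta$, once the labels of $H$ are added to the parameters.

Let $\gamma'$ be the maximum of $\delta$ and the $\gamma_{\chi_i}$, and write $K=K(\chi,H\cat\vec G)$. The side induction hypothesis ranks $Z$ below $\Omega_{n+1}$. The ranks that are relevant for $\vec c$ lie in $\Hu_{\gamma'+1}(K)$. Take $\gamma<\delta$ and a ranking $\rho$ of $T(Z)$ that witness the boundedness of $T$. Put
\[
R(H\cat\vec G)=\psi_n\bigl(\gamma'+1+\psi_{n+1}(\gamma+\rho(\vec c))\bigr).
\]
The inner argument lies in $C_{n+1}(\gamma)$ and below $\delta$. Hence the inner value decreases when $\vec G$ is extended, and it lies in $\Hu_{\gamma'+1}(K)$. The outer argument then lies in $C_n(\gamma'+1)$ and below $\gamma'+\Omega_{n+2}\leq\gamma_\chi$. So $R$ is as required.

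For plain $\chi$, the ordinal $\delta+\Omega_{n+3}$ witnesses the theorem. It lies below $\Om^2$, which gives the last claim.
\end{proof}

\section{Ranking the Graphs with an Excluded Minor}\label{sect:graphs}

In this section we deduce the upper bound. We consider a graph $G$ without isolated vertices, in setting~(G), and a tangle of large order.

A \emph{layout} of size $\alpha$ consists of the following. There is a set $Z$ of at most $\alpha$ \emph{apex} vertices, and a closed surface of genus at most $\alpha$. Some vertices of $G-Z$, the \emph{nodes}, are placed in the surface, on the boundaries of finitely many discs $c$ that meet in nodes only. The edges of $G$ are partitioned into sets $E_c$. If a vertex outside $Z$ is incident with $E_c$, it is a node of $c$, or it is no node and incident with no other part.

A \emph{cell} is a disc $c$ with at most three nodes for which $E_c$ is small. There are at most $\alpha$ other discs, the \emph{vortices}, and these are disjoint. If a vortex has nodes $w_1,\dots,w_n$ in this order, its graph minus $Z$ has a path-decomposition with bags $X_i\ni w_i$. The \emph{adhesion sets} $X_{i-1}\cap X_i$ have size at most $\alpha$, and the edges are distributed over the bags in small sets.

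The structure theorem \cite[(3.1)]{GM16}, in the form of~\cite[Theorem~7]{DKMW}, reads as follows.

\begin{theorem}[Robertson and Seymour]\label{thm:structure}
For each $p$ there is an $\alpha$ such that each tangle of sufficiently large order in a graph without a $K_p$ minor has a layout of size $\alpha$.
\end{theorem}

A cell is \emph{free} if any two or three of its nodes lie in a connected subgraph of $E_c$ that avoids $Z$ and the remaining node. We want to replace vortices by the following.

A \emph{border} is a sequence of cells $c_1,\dots,c_m$ that follow each other along one face, with distinct nodes $x_0,\dots,x_m$ such that $x_{i-1}$ and $x_i$ lie on $c_i$. It comes with lists $T_0,\dots,T_m$ of equal length at most $\alpha$, whose entries are neither nodes nor in $Z$. The cell $c_i$ may now also share the vertices in $T_{i-1}$ and $T_i$, where each of them occurs in an interval of consecutive cells and in the lists between these. We demand disjoint connected subgraphs of $E_{c_i}$, the \emph{tracks}, which join the $j$-th entries of $T_{i-1}$ and $T_i$. They avoid $Z$, the nodes and the subgraphs that witness that $c_i$ is free. Distinct borders have disjoint sets of nodes $x_i$.

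\begin{definition}
A layout of size $\alpha$ is \emph{tame} if it has no vortices and at most $\alpha$ borders, and if the following holds. All cells are free and have a node. There are at most $\alpha$ \emph{special} cells, which include the first and last cell of each border. Any set of non-special cells that contains $c$ shares at least as many nodes with the other cells as $c$ has nodes.
\end{definition}

\begin{lemma}\label{lem:tame}
Theorem~\ref{thm:structure} remains true for tame layouts.
\end{lemma}
\begin{proof}
A small set of edges that meets the rest of the graph in $Z$ only can be added to any cell or bag. We do this tacitly.

\emph{Step 1: We separate the vortices.} A cell with three nodes is free if one component of its interior is adjacent to all three. Otherwise it splits into free cells with fewer nodes, and similarly for two nodes. A vortex with at most three nodes is a cell, as an induction along its bags shows that it is small.

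Now form a net, with the nodes as black faces and the cells as boxes. For each vortex we add a cycle of boxes of degree four, one for each bag, around a \emph{vortex face}. A set of boxes with $k$ leaving wires gives an edge set of order at most $\alpha+(\alpha+1)k$. So we may pass to one component, drawn in its own surface, in which the given tangle induces a tangle of large order.

Put $q=\alpha+2$ and $d=2q+5$. Suppose that a fence of length at most $8d$ is essential or has two vortex faces in its hull. Add its nodes to $Z$, as well as the adhesion set at each place where it enters a vortex face. The cells and bags in the hull now meet the others in $Z$ only. The others are laid out in the big region, whose boundary circles we cap by discs. The surviving stretches of the vortices that were cut are disjoint. We concatenate those along the same cap, and merge bags that have lost their node with a neighbour.

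Either the genus has dropped, or there is a single cap and the number of vortices has dropped. We repeat with the new value of $\alpha$. After boundedly many rounds no such fence is left.

\emph{Step 2: We find a strip around each vortex.} Apply Lemma~\ref{lem:zone} at a vortex face $f$. By Step~1, no box is within reach $4d$ of two vortex faces, so the vortices can be treated independently. The union of the tree and the lenses has a disc neighbourhood, which contains all wires of level at most $d-2$. Let $\gamma$ be a shortest dual path from $f$ to an outer box. Let $\Gamma$ arise from the layout by replacing each cell with a clique on its nodes, drawn in that cell.

Smooth all boxes by level. For $j=3,5,\dots,2q+1$, the path $\gamma$ crosses one wire of level $j$. So the closed loop through this wire surrounds $f$. Following it, we find a cycle in $\Gamma$ around $f$ whose nodes have height $j$. This gives nested disjoint cycles $C_1,\dots,C_q$, each of which meets $\gamma$ in one node.

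Add the nodes of $\gamma$ up to $C_q$ to $Z$. Do the same with the adhesion set at which $\gamma$ leaves the vortex, and let the order of the bags start there. Each $C_j$ becomes a path, from $l_j$ to $r_j$ say. The \emph{strip} consists of the vortex and the part of $\Gamma$ on or inside $C_q$. Its plane part lies in a disc, whose boundary passes through $l_q,\dots,l_1$, the nodes of the vortex, and $r_1,\dots,r_q$. Write $L$ and $R$ for the sets of the $l_j$ and the $r_j$.

Any edge set $Y$ of bounded order within the strip is small. To see this, let $Y_i$ be its part in the first $i$ wedges. At most $2d$ wires join the lenses in these wedges to later lenses, and no node of the strip touches an outer box. So all $Y_i$ have bounded order. As each wedge is small, the claim follows by induction on $i$.

\emph{Step 3: We turn the strip into a border.} Consider $q$ disjoint paths from $L$ to $R$ in the strip, and let $P$ be the one that starts at $l_q$. It avoids the vortex. For if $w_i$ is its first node there, planarity forces the other $q-1>\alpha$ paths through the adhesion set $X_{i-1}\cap X_i$. By planarity again, $P$ ends at $r_q$.

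Let $S_P$ consist of the vortex and the part of $\Gamma$ on $P$ or below it, that is, on the side of the vortex. Choose the paths so that $S_P$ has as few vertices as possible. Write $x_0,\dots,x_m$ for the nodes of $P$. Each $x_i$ lies in a set of $q$ vertices that separates $L$ from $R$ in $S_P$. Otherwise Menger's theorem would give $q$ disjoint paths in $S_P-x_i$, against minimality.

The corresponding separations form a lattice. For $0<i<m$ take the leftmost one whose separator contains $x_i$. These are nested. With $L$ and $R$ as first and last separator, they define a path-decomposition of $S_P$ with $m$ bags. Each separator meets each of our paths exactly once. Let $T_i$ list the $i$-th separator without $x_i$, in the order of the paths.

Each cell below $P$ is a clique and thus lies in a bag. We distribute these cells and the edges of the vortex over the bags. The $i$-th bag becomes a cell $c_i$ with nodes $x_{i-1}$ and $x_i$. It is small by Step~2. Our paths provide the tracks and a connection between the two nodes. Here we use that old cells are free, and that none of them can serve two disjoint paths.

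The only exception occurs when the edge $x_{i-1}x_i$ belongs to a triangle above $P$. We then merge the cell of this triangle with $c_i$, which gains a third node. If the triangle has two edges on $P$, we merge it with both bags, and their common node ceases to be a node. If $m=0$, all of $S_P$ becomes one cell.

\emph{Step 4: We choose the special cells.} Start with the first and last cell of each border. Call a node of a set of cells \emph{shared} if it also lies on another cell. Unions of cells with at most four shared nodes have bounded order.

Consider the small unions that contain all special cells and have at most two shared nodes. If there are any, those with fewest shared nodes include a largest one, by submodularity. Declare a cell outside it special. This raises the minimum, so after three rounds no such union is left. Hence each set of non-special cells with at most two shared nodes is small.

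Suppose that such a set has fewer shared nodes than one of its cells has nodes. We may assume that it is connected through nodes that are not shared. Merge it into a single free cell. If it contains border cells, these form one interval between the two shared nodes, and the new cell is a border cell. The number of nodes drops, so the process ends with a tame layout.
\end{proof}

\begin{theorem}\label{thm:upper}
For each $p$, the graphs without a $K_p$ minor have a ranking with values below $\psi_0(\Om^2)$. Hence we have $o(\mathcal G)\leq\psi_0(\Om^2)$.
\end{theorem}
\begin{proof}
Adding a vertex that is adjacent to all others reflects the minor relation. So we may assume that there are no isolated vertices. Apply Theorem~\ref{thm:tree} to the edge set, with a dummy element $r$ of order zero.

A piece $A$ is viewed as a graph with numbered roots $\partial A$. We write $A\sqsubseteq B$ if $A$ has a minor model in $B$ that puts each root into the corresponding branch set. By Menger's theorem, the roots can be numbered so that condition~(i) of Corollary~\ref{cor:gap} holds. As before, only the pieces $A=A_\tau$ need attention. Fix a tame layout for $\tau$.

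We first choose $\sigma_\tau$. Consider the apex vertices, the nodes of special cells, and the first and last list of each border. At each of these boundedly many vertices fix an edge, or two edges in different cells if that is possible. Call these edges \emph{anchors}.

By tameness and Menger's theorem, the nodes of any cell $c$ are joined to nodes of special cells by disjoint paths through other cells. Together with the tracks, we get disjoint connected subgraphs outside $E_c$ that join the vertices in $\partial E_c$ to vertices with anchors. Suppose that $X\supseteq E_c$ contains no anchor outside $E_c$. Then each of these subgraphs meets $\partial X$, so that we have $\lambda(X)\geq\lambda(E_c)$.

Now let $Y$ be a component of $E_c$, and let $\bar Y$ be its closure, which is connected. If $\bar Y$ contains no anchor, we get $\lambda(\bar Y\cup E_c)\geq\lambda(E_c)$ and hence $\lambda(\bar Y\cap E_c)\leq\lambda(\bar Y)$. This forces $\bar Y\subseteq E_c$ and then $\bar Y=Y$. So by Lemma~\ref{lem:tangle}, there is a linked $P'$ of bounded order such that $Y\setminus P'$ is linked for all components $Y$ of all cells. These sets and $P'$ form $\sigma_\tau$.

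Call an edge \emph{hidden} if it lies in $P'$ or outside $A$, and \emph{visible} otherwise. The vertices in $\partial A\cup\partial P'$ that have a visible edge are now called roots. For each root, declare one cell with such an edge special. The \emph{list} of a cell consists of $Z$, its nodes, its two lists $T_{i-1},T_i$ if it is on a border, and the roots for which it was chosen.

In each cell, replace the hidden edges by a hidden clique on the listed vertices that they meet. Non-special cells keep their connections and tracks. The visible part of a cell is a union of children of $A$, which are glued along the list. We label the cell by the coincidences in its list, by its hidden clique, and by the word of its children with their places of attachment.

With the nodes as black faces and the borders as rings, we obtain a frame. Indeed, a set of cells with $k$ shared nodes has at least $2k$ leaving wires, which gives (N1) and (N2). The code of $A$ consists of the code of the frame, the labels of the special cells, the child $P'\cap A$, and the finite data on lists and roots.

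Consider an inequality of codes. By Lemma~\ref{lem:frame}, distinct nodes of the first frame correspond to disjoint black regions in the second. Each smoothed cell is free, so it realizes the required connection between its nodes. The order on each border is preserved. So the tracks of the smoothed border cells join the lists of consecutive matched cells. Together with the models within matched cells, we get a minor model that respects roots and hidden edges.

Hidden and visible edges meet in roots only, and each root lies in the branch set of a root. Hence the model restricts to the visible parts. Gluing in the child $P'\cap A$, we obtain the inequality between the pieces.

By Section~\ref{sect:collapse} and Theorem~\ref{thm:surface}, our codes come from a construction that is bounded below $\Om^2$, without parameters. Corollary~\ref{cor:gap}, applied with the empty space of constants, yields $\gamma<\Om^2$ and a ranking $\rho$ of our graphs with $\gamma+\rho(\vec G)\in C_0(\gamma)\cap\Om^2$. Then $\vec G\mapsto\psi_0(\gamma+\rho(\vec G))$ is the desired ranking.

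Finally, in a bad sequence whose first graph has $p$ vertices, no later graph has a $K_p$ minor. This gives the bound on $o(\mathcal G)$.
\end{proof}

\section{Bootstrapping the Lower Bound}\label{sect:lower}

It remains to show that the bound is attained. We first simulate a single collapse by graphs, then build a planar starting point, and finally iterate.

In this section, some vertices of a graph may carry labels from a linear order. In a minor model, the branch set of a vertex with label $x$ must contain a vertex with a label $\geq x$. A \emph{representation} of a linear order $A$ \emph{over} $X$ assigns $X$-labelled graphs $G(a)$ to its elements. We require that these graphs exclude a common clique minor, and that $G(a)\leq G(b)$ entails $a\leq b$.

\begin{lemma}\label{lem:boot}
Let $X$ be an initial segment of $Y$. Assume that $Y\setminus X$ has a representation $G$ over $Y$ in which all labels of $G(y)$ lie below $y$, and that passing from $y$ to a label of $G(y)$ always terminates. Then $Y$ has a representation over $X$. The labels for $y$ are the elements of $X$ that are reached in this way.
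\end{lemma}
\begin{proof}
Suppose that $G$ excludes $K_p$, where $p\geq2$. For $x\in X$, let $H(x)$ be a single root with label $x$. For $y\notin X$, take $G(y)$ without its labels and add a clique of size $p+2$. Join two of its vertices to all of $G(y)$, and let a third be the root. This is the \emph{top block}. Identify each formerly labelled vertex with the root of a copy of $H(z)$, where $z$ was its label.

The resulting graph $H(y)$ has no $K_{p+3}$ minor. A model of a 2-connected graph induces a model in a single block. Within a block, a model of $K_{p+2}$ has one vertex of the clique in each branch set.

We show that $H(y)\leq H(y')$ entails $y\leq y'$, by induction on the construction of $H(y')$. For $y\in X$ this holds since no label in $H(y')$ exceeds $y'$. Otherwise the top block of $H(y)$ is modelled in the top block of some $H(y'')$ within $H(y')$, where $y''\leq y'$. The root of that block is used by the clique. So all other branch sets stay inside $H(y'')$, and we may assume $y''=y'$.

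Now $G(y)$ is modelled in $G(y')$, as an unlabelled graph. Consider a vertex $u$ with label $z$. If $z\in X$, its branch set reaches a label $\geq z$ in some attached $H(z')$. If $z\notin X$, the top block of $H(z)$ is modelled in some attached $H(z')$, because the top clique is in use. As above, we then have $H(z)\leq H(z')$. In both cases we get $z\leq z'$, and the branch set of $u$ contains the vertex with label $z'$. So $G(y)\leq G(y')$ holds with labels.
\end{proof}

It follows that representations can be \emph{composed}. If $A$ is represented over $B$ and $B$ over $X$, both without $K_p$ minors, add a disjoint $K_p$ to the graphs for $A$. Then apply the lemma to the ordered sum $X+B+A$.

The starting point comes from planar graphs. Let $T$ be a finite tree with labels on its nodes and weights in $\mathbb N$ on its edges. We assume that the order of labels has a largest element, which does not occur in $T$.

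\begin{lemma}\label{lem:planar}
There are labelled planar graphs $G(T)$ such that $G(T)\leq G(T')$ yields an injection $f$ from the nodes of $T$ to those of $T'$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item The label of $f(v)$ is at least that of $v$.
\item If an edge $uv$ has weight $k$, all weights between $f(u)$ and $f(v)$ are at least $k$.
\item Suppose that the edges at $v$ have distinct weights, and that the edges at $f(v)$ have the same distinct weights. For each $u\neq v$, the paths from $v$ to $u$ and from $f(v)$ to $f(u)$ then start with the same weight.
\end{enumerate}
\end{lemma}
\begin{proof}
Give all nodes a height $M$ that is at least $3$ and exceeds each weight by at least $3$. Subdivide each edge of weight $k$, so that the height falls in unit steps to $k+2$ and rises again. Draw the resulting \emph{spine} in the plane and walk around it, repeating each visit to a vertex $4M$ times.

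For each position of the walk, add a \emph{column}. This is a path from the current vertex to a new vertex $z$, whose length is the height of that vertex. Triangulate between consecutive columns, by edges whose ends differ in height by at most one. Due to the repetitions, the result $G(T)$ is simple, and hence it is a maximal planar graph. Heights are distances from $z$. We give $z$ the largest label.

Extend a model of $G(T)$ to a partition of $G(T')$. By maximality, the induced map $\pi:G(T')\to G(T)$ sends edges to edges or vertices (cf.~\cite{DHK}). It fixes $z$, so it does not increase heights. Preimages of connected sets are connected. Let $f(v)$ be a node in $\pi^{-1}(v)$ as in~(a).

For an edge of $T'$ with weight $k$, take one column on each side of its lowest vertex. Without $z$ they form a path $S$ with $2k+3$ vertices of height at most $k+2$. Together with $z$, this path separates the two sides of the edge. Now the preimage of a subdivided edge $uv$ is connected and contains $f(u)$ and $f(v)$. So it meets the path $S$ of each edge between them, which gives~(b).

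For~(c), let $k_1>k_2>\dots$ be the weights at $v$, with neighbours $u_i$. Let $U_i$ be the corresponding components of the spine without $v$, and let $S_i$ be the corresponding paths at $f(v)$. By induction on $i$, we show that $f(u_i)$ lies beyond $S_i$ and that $\pi(S_i)$ meets no $U_j$ with $j\neq i$.

Suppose that $f(u_i)$ lies beyond $S_j$. Then $\pi(S_j)$ meets the subdivided edge $vu_i$, and it avoids $v$ for reasons of height. This gives $k_j\geq k_i$, and then $j=i$ by the induction hypothesis. So $\pi$ preserves the height of the middle vertex of $S_i$, and hence all heights on $S_i$. Thus $\pi(S_i)$ is connected, avoids $z$ and $v$, meets $U_i$, and has fewer than $2M$ vertices. It cannot cross the $4M$ columns at $v$ that lie between $U_i$ and another $U_j$.

Finally, the connected set $\pi^{-1}(U_i)$ contains $f(u_i)$ and avoids $z$ and all $S_j$ with $j\neq i$. So $f$ maps every node in $U_i$ beyond $S_i$.
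\end{proof}

We recall the notation system $(OT,\prec)$ from~\cite[Section~2]{Bu}. Its terms are weakly decreasing sums of principal terms $D_ub$ with $u\leq\omega$, which denote $\psi_u$. Sums are compared lexicographically, and principal terms by $(u,b)$. The normal form condition for $D_ub$ demands $c\prec b$ for each subterm $D_vc$ of $b$ that is reached through indices $\geq u$ only, including $v$.

Fix $N\geq1$. Let $O$ consist of the terms in which each subterm $D_\omega c$ has $c\prec D_N0$. By the normal form condition, $O$ contains all terms below $D_0D_\omega D_N0$. These have order type $\psi_0(\Om\cdot\Omega_N)$, and the supremum over $N$ is $\psi_0(\Om^2)$. Write $X_k$ for the set of principal terms in $O$ with index below $k$.

\begin{proposition}\label{prop:lower}
For each $k\leq N$, the order $O$ has a representation over $X_k$ in which the labels for $a$ are maximal subterms of $a$ in $X_k$.
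\end{proposition}
\begin{proof}
We begin with $k=N$. Call $a$ \emph{composite} if it has the form $h+D_nb+\rho$ with $N\leq n<\omega$, where $h$ collects the summands with index $\omega$. In this case put
\[
a^L=b,\qquad a^R=h+\rho,\qquad\ell(a)=h+D_n0.
\]
For other terms put $\ell(a)=a$. The map $\ell$ is weakly increasing, with $\ell(a)\preceq a$. Composite terms with the same value of $\ell$ are compared lexicographically by $(a^L,a^R)$.

The tree $T(a)$ has an \emph{entry} node with label $(0,\ell(a),0)$. If $a$ is composite, the entry is joined with weight $n+2$ to a \emph{core} node with label $(0,\ell(a),1)$. The core is joined to the entries of $T(a^L)$ and $T(a^R)$, with weights $n$ and $n+1$. We say that the entry and the core have \emph{value} $a$. In the tree for a whole term, we change the first component of the labels of the topmost entry and core to $1$. Labels are ordered lexicographically, and $(2,0,0)$ is added as the largest one.

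Suppose that $T(b)$ is attached to a core with weight $w$. Then the nodes of $T(b)$ that are reached from its entry through weights $\geq w$ have values $\preceq b$. Indeed, a step to the right decreases the value. For $b=a^L$, steps to the left are covered by the normal form condition. For $b=a^R$, no step to the left has sufficient weight.

Let $f$ be as in Lemma~\ref{lem:planar}. We claim that if a core $c$ and $f(c)$ have the same label, then their values satisfy $a\preceq a'$. We argue by induction on the length of $a$. It suffices to show $b\preceq b'$ for corresponding children $b,b'$, attached with weight $w$ say.

By (b) and (c), the entry of $T(b)$ is mapped to a node of $T(b')$ that is reached through weights $\geq w$. This gives $\ell(b)\preceq\ell(b')$. We are done unless equality holds and both terms are composite, with index $m$ say.

In this case the core $c_1$ of $T(b)$ is mapped to a node of $T(b')$ that is reached through weights $\geq\min(w,m+2)$. Its value is $\preceq b'$. This was shown above if $w\leq m+2$, and otherwise only the entry and the core of $T(b')$ can be reached. By~(a), the node $f(c_1)$ thus has the same label as $c_1$. The induction hypothesis yields $b\preceq b'$.

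For whole terms $a$ and $a'$, the image of the topmost entry shows $\ell(a)\preceq\ell(a')$. If this does not yet give $a\preceq a'$, the topmost core is mapped to the topmost core and the claim applies. So we have represented $O$ over the order of labels.

It remains to compose with some simple representations. A label $(i,\ell,j)$ is represented by a vertex with label $\ell$ and $2i+j$ further isolated vertices. A weakly decreasing sum is represented by isolated vertices that are labelled by its summands. The summands of a term $\ell(a)$ are represented over the sums of elements of $X_N$. Here we use a vertex with label $x$ for $x\in X_N$, a set of $n+2$ isolated vertices for $D_n0$, and an edge with the label $c$ at one end for $D_\omega c$.

Now assume that we have a representation $G$ over $X_{k+1}$. We represent $D_kb$ by $G(b)$. By the normal form condition, the labels of $G(b)$ lie below $D_kb$. So Lemma~\ref{lem:boot} represents $X_{k+1}$ over $X_k$. Composition yields the claim for $k$.
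\end{proof}

We can now combine our results.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The set $X_0$ is empty. So Proposition~\ref{prop:lower} gives an order reflecting map from $\psi_0(\Om\cdot\Omega_N)$ into $\mathcal G$, for each $N$. Such a map sends descending sequences to bad ones, which yields $o(\mathcal G)\geq\psi_0(\Om^2)$. The converse inequality is Theorem~\ref{thm:upper}.
\end{proof}

The maps in Section~\ref{sect:lower} are primitive recursive, and their verification is finite combinatorics. The theory $\Pi^1_1\text{-}\mathbf{CA}$ with full induction has ordinal $\psi_0(\Om\cdot\varepsilon_0)$ (see~\cite{KR}). So the case $N=1$ shows that this theory cannot prove the graph minor theorem. We have not formalized the upper bound in a weak base theory. It would be interesting to do so, in order to obtain an equivalence between the graph minor theorem and the well-foundedness of $\psi_0(\Om^2)$ over $\mathbf{RCA_0}$. Another question concerns the second theorem for which Krombholz and Rathjen give their bounds: does the immersion relation have the same maximal order type?

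\end{document}
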